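\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\om}{\omega}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bG}{\mathbb G}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
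\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}

\title{Geodesic Rays and K--Stability of Log Terminal Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,\Delta)$ be a projective klt pair with an ample line bundle $L$. We prove that the K--energy is coercive if and only if $(X,\Delta;L)$ is uniformly K--stable, with the same optimal constant on both sides. The same holds modulo automorphisms. This settles the stability half of the uniform Yau--Tian--Donaldson conjecture for log terminal varieties with arbitrary polarization. We turn a diverging sequence of potentials into a geodesic ray, and approximate this ray by test configurations without raising the slope of the K--energy. As an application, uniformly K--stable smoothable klt varieties carry singular cscK metrics.
\end{abstract}

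\section{Introduction and Main Results}

Let $X$ be a normal complex projective variety of dimension $n$, and $\Delta$ an effective $\bQ$--divisor such that $(X,\Delta)$ is klt. Let $L$ be an ample line bundle and $V=L^n$. We fix a smooth metric $h$ on $L$ with positive curvature $\om$, and a smooth metric on $K_X+\Delta$ with curvature $\eta$. Then $-C\om\le\eta\le C\om$ for some $C$. Our convention is $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

Choose a log resolution $\pi:Y\to X$ and write
$$K_Y+B=\pi^*(K_X+\Delta),\qquad B=\sum_j b_jB_j,\quad b_j<1 .$$
We keep the symbols $L,\om,\eta$ for the pullbacks to $Y$ and to varieties over $Y$. Since $X$ is normal, $X$ and $Y$ have the same $\om$--psh functions. The metric on $K_X+\Delta$ determines a finite measure, which we normalize to have mass one. On $Y$ it reads
$$\mu=\prod_j|\zeta_j|^{-2b_j}\,dV,$$
where $\zeta_j$ is the canonical section of $\mathcal O(B_j)$, measured in a smooth metric, and $dV$ is a smooth volume form.

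Let $\cE$ be the space of $\om$--psh functions of finite energy \cite{BEGZ,BBEGZ}. For $u\in\cE$ put $\om_u=\om+dd^cu$ and $\MA(u)=V^{-1}\om_u^n$. The Aubin--Mabuchi energy and its twisted version are
$$\AM(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\om_u^j\wedge\om^{n-j},\qquad
\AM_\eta(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\eta\wedge\om_u^j\wedge\om^{n-1-j}.$$
Let $\Ent(u)\in[0,\infty]$ be the entropy of $\MA(u)$ relative to $\mu$, and let $\bar S=-nV^{-1}(K_X+\Delta)\cdot L^{n-1}$. The K--energy and Aubin's functional are
$$\cM(u)=\Ent(u)+\AM_\eta(u)+\bar S\,\AM(u),\qquad J(u)=\int u\,\MA(0)-\AM(u).$$
When $X$ is smooth and $\Delta=0$, the critical points of $\cM$ are the K\"ahler metrics of constant scalar curvature (cscK) in $c_1(L)$. The K--energy is \emph{coercive} if the following threshold is positive:
$$\sigma_{\rm an}=\sup\{\sigma\in\bR:\ \cM-\sigma J\text{ is bounded below on }\cE\}.$$

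On the algebraic side, a normal ample test configuration for $(X,L)$ has invariants $\cM^\NA$ and $J^\NA$, recalled in Section 2.2. The first is the Donaldson--Futaki invariant when the central fibre is reduced. The second is positive unless the test configuration is trivial. Put
$$\sigma_{\rm K}=\inf\frac{\cM^\NA}{J^\NA},$$
the infimum being over non-trivial normal ample test configurations. The triple $(X,\Delta;L)$ is \emph{K--semistable} if $\sigma_{\rm K}\ge0$, and \emph{uniformly K--stable} if $\sigma_{\rm K}>0$ \cite{BHJ1}. Our main result identifies the two thresholds.

\begin{mainthm}\label{thm1}
For every polarized klt pair $(X,\Delta;L)$ we have $\sigma_{\rm an}=\sigma_{\rm K}$. In particular, the K--energy is coercive if and only if $(X,\Delta;L)$ is uniformly K--stable.
\end{mainthm}

The inequality $\sigma_{\rm an}\le\sigma_{\rm K}$ is due to Boucksom--Hisamoto--Jonsson \cite{BHJ2}. The passage from stability to coercivity was known in two situations. For log Fano pairs with $L=-(K_X+\Delta)$, it is due to Berman--Boucksom--Jonsson in the smooth case \cite{BBJ} and to Li--Tian--Wang and Li in general \cite{LTW,Li3}. For smooth $X$ and any $L$, Li \cite{Li1} deduced coercivity from the stronger condition of K--stability for models. Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ} then obtained equivalences with strengthened stability notions. Finally, Trusiani \cite{Tr} showed that test configurations suffice, by proving a conjecture of Li \cite{Li2} on Fujita approximation. Together with the work of Chen--Cheng \cite{CC}, this gives the uniform Yau--Tian--Donaldson correspondence for manifolds.

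The extension to singular varieties is raised as an open problem in \cite{Tr}. The closest earlier work is that of Han--Liu \cite{HL}, which follows the non-Archimedean approach and uses stability for models (see the account in \cite{Tr}). Theorem \ref{thm1} uses only test configurations, and assumes nothing about the singularities beyond klt. In particular it does not rely on the envelope conjecture of non-Archimedean pluripotential theory.

The proof starts from an idea of Darvas--He \cite{DH}. They join a base point to the points of a diverging K\"ahler--Ricci trajectory by geodesic segments. Convexity of the K--energy bounds the entropy along these segments, and compactness produces a limiting ray. We apply this to a sequence that violates coercivity, as is done on manifolds in \cite{BBJ,Li1}. The problem is then to make the ray algebraic.

A \emph{subgeodesic ray} is a curve $(0,\infty)\ni t\mapsto u_t\in\cE$ such that $u(y,z)=u_{-\log|z|^2}(y)$ is $\om$--psh on $Y\times\bD^*$. Each test configuration has such a ray attached to it. We compare potentials by means of
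$$I_1(u,v)=2\AM(\max(u,v))-\AM(u)-\AM(v),$$
which dominates their $d_1$ distance.

\begin{mainthm}\label{thm2}
Let $t\mapsto\ell_t\le0$ be a subgeodesic ray with $\cM^\infty:=\limsup_{t\to\infty}\cM(\ell_t)/t<\infty$. For every $\varepsilon>0$ there is a normal ample test configuration for $(X,L)$, with ray $t\mapsto v_t$, such that
$$\limsup_{t\to\infty}\frac{I_1(\ell_t,v_t)}t\le\varepsilon,\qquad \cM^\NA\le\cM^\infty+\varepsilon .$$
\end{mainthm}

On a manifold, the multiplier ideals of a ray become globally generated after a fixed ample twist, and so define test configurations \cite{BBJ}. On $Y$ such a twist does not descend to $X$. Perturbing $L$ to an ample class on $Y$ is not harmless either: the usual proof of convexity of the K--energy then breaks down if some $b_j$ is negative.

We avoid global generation altogether. A multiplier ideal of the ray, enlarged by a small multiple of the log discrepancy, defines a big line bundle on a model of $Y\times\bP^1$. Its volume bounds the energy of the ray from above. The moving parts of its linear systems are test configurations for $(X,L)$ itself, and they recover this volume from below. The device of adding the log discrepancy, and of testing the entropy against the resulting exponential weight, is adapted from \cite{DZ}. The entropy of the moving parts is controlled by Trusiani's theorem.

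The argument is equivariant. Let $\bG$ be a connected reductive group acting on $(X,\Delta;L)$. Let $\bK$ be a maximal compact subgroup and $\bT$ the identity component of the center. We take $h$ and $\mu$ to be $\bK$--invariant and $\pi$ to be $\bG$--equivariant. Define $g\cdot u$ by $g^*(he^{-u})=he^{-g\cdot u}$, and put $J_\bT(u)=\inf_{g\in\bT}J(g\cdot u)$. The algebraic counterpart $J_\bT^\NA$ is Hisamoto's reduced norm \cite{Hi}, recalled in Section 2.2.

\begin{mainthm}\label{thm3}
For $\delta>0$ the following are equivalent:
\begin{itemize}
\item[(i)] $\cM^\NA\ge\delta J_\bT^\NA$ for all $\bG$--equivariant normal ample test configurations;
\item[(ii)] for every $\sigma<\delta$, the functional $\cM-\sigma J_\bT$ is bounded below on the $\bK$--invariant elements of $\cE$.
\end{itemize}
Hence $\bG$--uniform K--stability is equivalent to coercivity of the K--energy modulo $\bT$.
\end{mainthm}

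Finally we record some consequences. A \emph{singular cscK metric} is a current $\om_u$, with $u$ bounded, that is a K\"ahler metric of constant scalar curvature on $X_{\rm reg}$.

\begin{maincor}\label{cor4}
Suppose $(X,\Delta;L)$ is uniformly K--stable. Then $\cM$ has a minimizer in $\cE$. Suppose in addition that $\Delta=0$ and that $(X,L)$ is the central fibre of a flat polarized family over the disc, with normal fibres and normal $\bQ$--Gorenstein total space. Then the nearby fibres are uniformly K--stable. If they are smooth, then $c_1(L)$ contains a singular cscK metric.
\end{maincor}

The statements about families combine Theorem \ref{thm1} with results of Pan--T\^o--Trusiani \cite{PTT}. In the same way, Theorem \ref{thm1} supplies the coercivity needed in the existence theorem of Pan--T\^o \cite{PT} for varieties with a suitable resolution. We do not prove that the minimizer is a singular cscK metric on every klt variety, nor that existence of such a metric implies uniform stability. These analytic questions form the other half of the singular conjecture.

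\section{Preliminaries}

The group $\bG$ is fixed throughout. For Theorems \ref{thm1} and \ref{thm2} it is trivial, and then $J_\bT=J$.

\subsection{The K--Energy on $\cE$}

We use the following standard facts \cite{BEGZ,BBGZ,BBEGZ}. The energy $\AM$ is increasing, upper semicontinuous for the $L^1$ topology, and satisfies
\begin{equation}\label{concave}
\AM(v)-\AM(u)\le\int(v-u)\,\MA(u).
\end{equation}
It is convex along subgeodesics and affine along geodesics. If $U$ is a locally bounded $\om$--psh function on $Y\times\Omega$, with $\Omega$ a Riemann surface, then
\begin{equation}\label{ddcAM}
dd^c_z\,\AM(U(\cdot,z))=\frac1{(n+1)V}\,({\rm pr}_\Omega)_*(\om+dd^cU)^{n+1}.
\end{equation}
There is a constant $C_0$ with $0\le\sup u-\int u\,\MA(0)\le C_0$ on $\cE$. Elements of $\cE$ have zero Lelong numbers on $Y$ \cite[Theorem 1.1]{DDL}.

Changing the reference metrics changes $\AM$ and $\cM$, viewed as functionals of $he^{-u}$, by additive constants. So for $g\in\bG$,
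\begin{equation}\label{cocycle}
\AM(g\cdot u)=\AM(u)+\AM(g\cdot0),\qquad \cM(g\cdot u)=\cM(u)+\cM(g\cdot0)-\cM(0).
\end{equation}
In particular $I_1$ is $\bG$--invariant.

The next estimate is a variant of those in \cite{BBGZ,BBJ}. It has no additive constant and is homogeneous of degree one, so it can be divided by $t$ along rays.

\begin{proposition}\label{cont}
For every $\tau>0$ there is $C_\tau$ such that, for all $u,v\in\cE$,
\begin{gather*}
|\AM(u)-\AM(v)|+|\AM_\eta(u)-\AM_\eta(v)|+|J(u)-J(v)|\le\tau J(u)+C_\tau I_1(u,v),\\
|J_\bT(u)-J_\bT(v)|\le\tau J_\bT(u)+C_\tau I_1(u,v).
\end{gather*}
\end{proposition}

\begin{proof}
By truncation we may assume the potentials are bounded. Suppose first that $u\le v$. Put $d=\AM(v)-\AM(u)=I_1(u,v)$ and
$$q_j=V^{-1}\int(v-u)\,\om^j\wedge\om_u^{n-j},\qquad 0\le j\le n.$$
Then $0\le q_0\le(n+1)d$. With $\Theta=V^{-1}\om^j\wedge\om_u^{n-1-j}$, integration by parts gives
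$$q_{j+1}-q_j=\int d(v-u)\wedge d^cu\wedge\Theta,\qquad \int d(v-u)\wedge d^c(v-u)\wedge\Theta=\int(v-u)(\om_u-\om_v)\wedge\Theta\le q_j.$$
We also have $\int du\wedge d^cu\wedge\Theta\le(n+1)J(u)$. By Cauchy--Schwarz,
$$q_{j+1}\le q_j+\sqrt{(n+1)J(u)\,q_j}.$$
Induction on $j$ shows that $q_j\le\tau J(u)+C_\tau d$ for every $\tau>0$. Now $J(v)-J(u)=q_n-d$, and
$$|\AM_\eta(v)-\AM_\eta(u)|\le\frac CV\sum_{j=0}^{n-1}\int(v-u)\,\om\wedge\om_u^j\wedge\om_v^{n-1-j}\le Cn\,q_1,$$
because replacing a factor $\om_v$ by $\om_u$ increases these integrals. This proves the first estimate when $u\le v$.

In general, compare both $u$ and $v$ with $\max(u,v)$. This gives the first estimate with $\tau(J(u)+J(v))$ in place of $\tau J(u)$. Taking $\tau=1/2$ yields $J(v)\le3J(u)+CI_1(u,v)$, which removes $J(v)$. For the second estimate we may assume $\tau<1$. Apply the first one to $g\cdot u$ and $g\cdot v$, and take the infimum over $g\in\bT$.
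\end{proof}

Comparing a potential with $0$, we obtain
\begin{equation}\label{linbound}
|\cM(u)-\Ent(u)|\le-C\,\AM(u),\qquad J(u)\le-\AM(u),\qquad\text{for } u\le0.
\end{equation}

A sequence converges \emph{strongly} in $\cE$ if it converges in $L^1$ and its energies converge. If $u_j\to u$ strongly, then $I_1(u_j,u)\to0$ by monotonicity and upper semicontinuity of $\AM$. Hence $\AM_\eta$, $J$ and $J_\bT$ are strongly continuous. The operator $\MA$ is strongly continuous too, so $\Ent$ and $\cM$ are strongly lower semicontinuous. Since $\mu$ has an $L^p$ density for some $p>1$, the following compactness theorem applies.

\begin{theorem}[{\cite[Theorem 2.17]{BBEGZ}}]\label{compact}
For every $C$, the set $\{u\in\cE:\ \sup u=0,\ \Ent(u)\le C\}$ is strongly compact.
\end{theorem}

As in \cite{BDL}, this reduces lower bounds for $\cM$ to bounded potentials.

\begin{proposition}\label{bounded}
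If $u\in\cE$ is $\bK$--invariant and $\Ent(u)<\infty$, then there are bounded $\bK$--invariant $u_j$ converging strongly to $u$, with $\cM(u_j)\to\cM(u)$.
\end{proposition}

\begin{proof}
Assume $\sup u=0$ and write $\MA(u)=f\mu$. Solve $\MA(u_j)=c_j\min(f,j)\mu$ with $\sup u_j=0$, where $c_j\to1$ normalizes the mass. The solution is bounded and unique \cite{EGZ}, hence invariant. Dominated convergence gives $\Ent(u_j)\to\Ent(u)$. By Theorem \ref{compact} and uniqueness in $\cE$ \cite{BEGZ}, $u_j\to u$ strongly.
\end{proof}

Convexity of the K--energy is due to Berman--Berndtsson \cite{BB} for K\"ahler classes. Di Nezza--Lu \cite{DL} extended it to geodesics between potentials with minimal singularities in a big and nef class. We deduce the version for pairs.

\begin{proposition}\label{convex}
The functional $\cM$ is convex along the geodesic segment joining two bounded potentials of finite entropy.
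\end{proposition}

\begin{proof}
Write $dd^c\log|\zeta_j|^2=[B_j]-\eta_j$. For bounded $u$, integration by parts gives
$$\int\log|\zeta_j|^2\,(\MA(u)-\MA(0))=\AM_{[B_j]}(u)-\AM_{\eta_j}(u).$$
The form $\eta-\sum b_j\eta_j$ is the curvature of the metric on $K_Y$ defined by $dV$. Therefore
$$\cM(u)=\cM_Y(u)+\sum_jb_j\AM_{[B_j]}(u)+c_1\AM(u)+c_2,$$
where $\cM_Y$ is the K--energy of the big and nef class $L$ on the manifold $Y$. It is convex along the segment by \cite{DL}. If $B_j$ is exceptional, then $L^{n-1}\cdot B_j=0$, so the positive measures defining $\AM_{[B_j]}$ vanish. Otherwise $b_j\ge0$, and $\AM_{[B_j]}$ is a positive multiple of the Aubin--Mabuchi energy of $u|_{B_j}$. This is convex along the restricted segment, which is a bounded subgeodesic.
\end{proof}

\subsection{Test Configurations and Their Rays}

A \emph{model} is a smooth projective variety $\cZ$ with a $\bC^*$--equivariant birational morphism to $Y\times\bP^1$ that is an isomorphism over $\bP^1\setminus\{0\}$. Let $z$ be the coordinate on $\bP^1$ and $\cZ_0={\rm div}_0(z)$ the central fibre. A divisor is \emph{vertical} if it is supported on $\cZ_0$. The \emph{log discrepancy divisor} is the vertical divisor $\cA_\cZ$ whose coefficient along a component $F$ of $\cZ_0$ is
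\begin{equation}\label{Adef}
1+\ord_F(K_{\cZ/Y\times\bP^1})-\ord_F(B\times\bP^1)-\ord_F(z).
\end{equation}
It is effective, because $(Y\times\bP^1,B\times\bP^1+Y\times\{0\})$ is sub-lc.

Let $P=L+D$, where $D$ is a vertical $\bQ$--divisor, and suppose $P$ is semiample over $\bP^1$. The relative ample model of $P$ is a normal ample test configuration for $(X,L)$, and every such test configuration arises in this way. By the projection formula, its invariants from \cite[\S7]{BHJ1} are
\begin{gather*}
\AM^\NA=\frac{P^{n+1}}{(n+1)V},\qquad R^\NA=\frac{P^n\cdot(K_X+\Delta)}V,\qquad H^\NA=\frac{P^n\cdot\cA_\cZ}V,\\
J^\NA=\frac{P\cdot L^n}V-\AM^\NA,\qquad \cM^\NA=H^\NA+R^\NA+\bar S\,\AM^\NA .
\end{gather*}

For $k$ large and divisible, $kP$ is generated over $\bC\subset\bP^1$ by finitely many sections $f_\alpha z^{-\lambda_\alpha}$, with $0\neq f_\alpha\in H^0(X,kL)$. The \emph{ray} of the test configuration is
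\begin{equation}\label{FS}
v_t=\frac1k\log\sum_\alpha e^{\lambda_\alpha t}|f_\alpha|^2_{h^k}.
\end{equation}
Other choices change $v$ by a bounded amount for $t\ge 0$.

\begin{theorem}[{\cite[\S\S3--4]{BHJ2}}]\label{slope}
As $t\to\infty$, the quotients $\AM(v_t)/t$, $\AM_\eta(v_t)/t$, $J(v_t)/t$ and $\cM(v_t)/t$ converge to $\AM^\NA$, $R^\NA$, $J^\NA$ and $\cM^\NA$ respectively.
\end{theorem}

If the test configuration is $\bG$--equivariant, we choose the $f_\alpha$ to be $\bT$--eigenvectors, with weights $\chi_\alpha$, in such a way that $v_t$ is $\bK$--invariant. Write $\bT=(\bT\cap\bK)\cdot\{e^\xi:\xi\in N_\bR\}$, where $N_\bR$ is the real span of the cocharacters. We normalize $e^\xi$ so that $e^{t\xi}\cdot v_t$ is given by \eqref{FS} with $\lambda_\alpha+\langle\chi_\alpha,\xi\rangle$ in place of $\lambda_\alpha$. By \eqref{cocycle}, $\AM(e^\xi\cdot0)$ is linear in $\xi$. Hence $J(e^{t\xi}\cdot v_t)=t\,j(\xi)+o(t)$, \emph{uniformly} in $\xi$, where
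$$j(\xi)=\frac1k\max_\alpha\big(\lambda_\alpha+\langle\chi_\alpha,\xi\rangle\big)-\AM(e^\xi\cdot0)-\AM^\NA .$$
The number $j(\xi)$ is the $J^\NA$ invariant of the twist by $\xi$, and by definition $J_\bT^\NA=\inf_\xi j(\xi)$. We have thus recovered the formula of \cite{Hi,Li3}:
\begin{equation}\label{slopeT}
\lim_{t\to\infty}J_\bT(v_t)/t=J_\bT^\NA .
\end{equation}

\subsection{Volumes of Vertical Divisors}

Let $\cY$ be a model, and let $\cB$ be the strict transform of $B\times\bP^1$. We assume that $\cY_0+\cB$ has simple normal crossing support, and we write $\cA=\cA_\cY$.

Suppose $D\ge0$ is a vertical $\bQ$--divisor and $c\ge0$ is rational. For divisible $k$, the space $H^0(\cY,k(L+D))$ is spanned by sections $fz^{-\lambda}$ with $f\in H^0(X,kL)$ and $\lambda\ge0$. Replacing $D$ by $D+c\cY_0$ shifts these weights by $kc$, and adds a full copy of $H^0(X,kL)$ in each weight $0\le\lambda<kc$. So the volume increases by $(n+1)Vc$. For any vertical divisor $D$ we may therefore define
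$$\cV(D)=\frac{\vol(L+D+c\cY_0)}{(n+1)V}-c,\qquad c\gg0 .$$
Note that $L+D+c\cY_0$ is big for large $c$. The function $\cV$ is $C^1$, because the volume is $C^1$ on the big cone \cite{BFJ}. It is also \emph{concave}. Indeed, $(\cV+c)^{1/(n+1)}$ is concave on any given bounded convex set once $c$ is large, by log-concavity of the volume, and
$$\cV=\lim_{c\to\infty}(n+1)c^{\frac n{n+1}}\Big((\cV+c)^{\frac1{n+1}}-c^{\frac1{n+1}}\Big).$$

For a $\bQ$--divisor $D$, let $|\zeta_D|$ denote the modulus of a local equation. We say that a subgeodesic ray $u$ has \emph{poles bounded by} the vertical divisor $D$ if $u+\log|\zeta_D|^2$ is locally bounded above near $\cY_0$. The ray \eqref{FS} of $P=L+D$ has this property, since $v+\log|\zeta_D|^2$ is locally bounded.

\begin{proposition}\label{volbound}
If a subgeodesic ray $u$ has poles bounded by $D$, then $$\lim_{t\to\infty}\AM(u_t)/t\le\cV(D).$$
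\end{proposition}

\begin{proof}
Replacing $(u_t,D)$ by $(u_t+ct,D+c\cY_0)$, we may assume $D\ge\cY_0$. Choose $C$ with $u_t\le C$ for $1\le t\le2$. Put $U_t=\max(u_t-C,0)$ for $t\ge1$, and extend $U$ by zero over the rest of $\bP^1\setminus\{0\}$. Then $U$ is $\om$--psh and locally bounded on $Y\times(\bP^1\setminus\{0\})$, and its poles are bounded by $D$.

The local functions $U+\log|\zeta_D|^2$ extend across $\cY_0$ as $\om$--psh functions. They define a closed positive current in $c_1(L+D)$ that equals $\om+dd^cU$ off $\cY_0$. The non-pluripolar mass of such a current is at most the volume of its class \cite{Bo,BEGZ}. Thus
$$\int_{Y\times(\bP^1\setminus\{0\})}(\om+dd^cU)^{n+1}\le\vol(L+D)=(n+1)V\,\cV(D).$$
The convex function $t\mapsto\AM(U_t)$ vanishes for $t\le2$. By \eqref{ddcAM}, its slope at infinity is at most $\cV(D)$. Finally, $u_t\le U_t+C$ for $t\ge1$.
\end{proof}

We next approximate $\cV(D)$ from below. The algebraic input is the following theorem, which concerns smooth varieties only. Part (i) is Fujita's theorem together with the differentiability theorem of \cite{BFJ}. Part (ii) is Trusiani's theorem that base ideals give a special Fujita approximation \cite[Theorem B and its proof, Lemma 4.3]{Tr}.

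\begin{theorem}\label{fujita}
Let $\cL$ be a big $\bQ$--line bundle on a smooth projective variety $\cY$ of dimension $n+1$. For divisible $k$, let $p_k:\cY_k\to\cY$ be a log resolution of the base ideal of $|k\cL|$, and let $kP_k$ be the free part of $p_k^*|k\cL|$. Then, along a sequence $k\to\infty$:
\begin{itemize}
\item[(i)] $P_k^{n+1}\to\vol(\cL)$, and $(n+1)P_k^n\cdot p_k^*\Gamma\to\frac d{ds}\big|_{s=0}\vol(\cL+s\Gamma)$ for every divisor $\Gamma$;
\item[(ii)] $P_k^n\cdot K_{\cY_k/\cY}\to0$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{approx}
Let $D$ be a vertical $\bQ$--divisor on $\cY$. There is a sequence of test configurations $P_k$ for $(X,L)$, whose rays have poles bounded by $D$, such that
$$\AM^\NA(P_k)\to\cV(D),\qquad \limsup_kH^\NA(P_k)\le\partial_\cA\cV(D).$$
If $\cY$ is $\bG$--equivariant, so are the $P_k$.
\end{proposition}

\begin{proof}
Adding $c\cY_0$ raises $\AM^\NA$ and $\cV$ by $c$, and changes neither $H^\NA$ nor $\partial_\cA\cV$. So we may assume $D\ge\cY_0$. Then $\cL=L+D$ is big. For large divisible $k$, the sections coming from $H^0(X,kL)$ generate $k\cL$ away from $\cY_0$. The base ideal of $|k\cL|$ is therefore cosupported on $\cY_0$, and it is invariant under $\bC^*$ (and $\bG$).

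We take $p_k$ equivariant and an isomorphism off $\cY_0$. Then $\cY_k$ is a model, and $P_k=L+D_k$ is semiample with $D_k\le p_k^*D$ vertical. So $P_k$ defines a test configuration for $(X,L)$ whose ray has poles bounded by $D$. Theorem \ref{fujita}(i) gives $\AM^\NA(P_k)\to\cV(D)$.

Let $F$ be a component of the central fibre of $\cY_k$, and put $\kappa=\ord_FK_{\cY_k/\cY}$. By \eqref{Adef},
$$\ord_F\cA_{\cY_k}=\ord_F(p_k^*\cA)+1+\kappa-\ord_F(\cY_{0,\red})-\ord_F(\cB).$$
We have $\ord_F(\cY_{0,\red})\ge1$. Since the pair $(\cY,\cY_{0,\red}+\cB_\red)$ is lc, it follows that $\ord_F(\cB_\red)\le\kappa$. With $b\ge0$ an upper bound for the $|b_j|$, we conclude that
$$\cA_{\cY_k}\le p_k^*\cA+(1+b)K_{\cY_k/\cY}.$$
Intersect with $P_k^n$, which is a power of a nef class, and apply both parts of Theorem \ref{fujita}.
\end{proof}

\section{Proof of the Main Results}

We begin with the construction of the ray, which follows \cite[Theorem 3.2]{DH}.

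\begin{theorem}\label{ray}
Suppose $\cM$ is $\bT$--invariant, and $\cM-\sigma J_\bT$ is not bounded below on the $\bK$--invariant elements of $\cE$, for some $\sigma\in\bR$. Then there is a $\bK$--invariant subgeodesic ray $t\mapsto\ell_t\le0$ such that
$$\AM(\ell_t)=-t,\qquad t-C\le J_\bT(\ell_t)\le t,\qquad \cM(\ell_t)\le\cM(0)+\sigma t .$$
\end{theorem}

Since $\AM(\ell_t)$ is affine, $\ell$ is in fact a geodesic ray.

\begin{proof}
By Proposition \ref{bounded} there are bounded invariant potentials $u_j$ with $\cM(u_j)\le\sigma J_\bT(u_j)-j$. After moving $u_j$ by $\bT$ and adding a constant, we have $\sup u_j=0$ and $J(u_j)\le J_\bT(u_j)+1$. Put $t_j=-\AM(u_j)$. Then
$$J_\bT(u_j)\le t_j\le J_\bT(u_j)+C_0+1,$$
so $\cM(u_j)\le\sigma t_j-j+C$. By \eqref{linbound} we also have $\cM(u_j)\ge-Ct_j$. Hence $t_j\to\infty$, and $\cM(u_j)\le\cM(0)+\sigma t_j$ for large $j$.

Let $[0,t_j]\ni t\mapsto u^j_t$ be the geodesic from $0$ to $u_j$. It is $\bK$--invariant and $\AM(u^j_t)=-t$. Constant curves are subgeodesics, so the comparison principle shows that $u^j_t$ decreases in $t$. In particular $u_j\le u^j_t\le0$ and $\sup u^j_t=0$.

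For $g\in\bT$ we have $g\cdot u_t^j\ge g\cdot u_j$, and the energies of these two potentials differ by $t_j-t$. Thus $J(g\cdot u^j_t)\ge J(g\cdot u_j)-(t_j-t)$, which gives
$$J_\bT(u^j_t)\ge t-C_0-1 .$$
Proposition \ref{convex} and \eqref{linbound} give
$$\cM(u^j_t)\le\cM(0)+\sigma t,\qquad \Ent(u^j_t)\le C(1+t).$$

The functions $t\mapsto\int u^j_t\,\MA(0)$ are convex and uniformly bounded, and $u^j_t$ is monotone in $t$. So the curves $t\mapsto u^j_t$ are equicontinuous in $L^1$ on compact subsets of $(0,\infty)$. After passing to a subsequence, the complexifications converge in $L^1_{\rm loc}(Y\times\bD^*)$ to an $\om$--psh function $\ell$, and $u^j_t\to\ell_t$ in $L^1$ for every $t>0$. By Theorem \ref{compact} this convergence is strong. The estimates pass to the limit because $\AM$ and $J_\bT$ are continuous and $\cM$ is lower semicontinuous. The bound $J_\bT(\ell_t)\le t$ follows from \eqref{linbound}.
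\end{proof}

Next we prove Theorem \ref{thm2}, in equivariant form.

\begin{theorem}\label{algebraic}
Let $t\mapsto\ell_t\le0$ be a $\bK$--invariant subgeodesic ray such that $\cM^\infty=\limsup_t\cM(\ell_t)/t<\infty$. For every $\varepsilon>0$ there is a $\bG$--equivariant normal ample test configuration, with ray $v$, such that
$$\limsup_{t\to\infty}I_1(\ell_t,v_t)/t\le\varepsilon,\qquad\cM^\NA\le\cM^\infty+\varepsilon .$$
\end{theorem}

\begin{proof}
The function $\AM(\ell_t)$ is convex and non-positive, so $e=\lim_t\AM(\ell_t)/t$ exists and is finite. By \eqref{linbound},
$$\mathfrak h:=\limsup_{t\to\infty}\Ent(\ell_t)/t<\infty .$$
Fix $\delta_0\in(0,1)$ with $b_j\le1-\delta_0$ for all $j$. Given a rational number $s\in(0,1/2)$, choose an integer $m\ge1/(\delta_0s^2)$ and put
\begin{equation}\label{param}
\beta=\frac{1-s}s,\qquad\text{so that}\qquad 1-\beta s=s,\qquad \frac\beta m\le\delta_0s,\qquad \frac2m\le2s^2 .
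\end{equation}

\emph{Step 1: the model.} As $\ell\le0$, it extends to an $\om$--psh function on $Y\times\bD$. Let $\mathfrak a$ be the multiplier ideal of $m\ell$ on this manifold. Each $\ell_t$ has zero Lelong numbers, so the same is true of $\ell$ on $Y\times\bD^*$. By Skoda's theorem, $\mathfrak a$ is cosupported on $Y\times\{0\}$. It is invariant under $\bK\times S^1$, and hence extends to a $\bG\times\bC^*$--invariant algebraic ideal on $Y\times\bP^1$.

Choose an equivariant model $\cY$ as in Section 2.3 such that $\mathfrak a\cdot\mathcal O_\cY=\mathcal O_\cY(-mN)$, where $N$ is a vertical $\bQ$--divisor. Cover $Y\times\{0\}$ by finitely many small open sets $W$. On each of them put $\psi=\frac1m\log\sum_\nu|f_\nu|^2$, where the $f_\nu$ generate $\mathfrak a$ near $\overline W$. If $d\lambda$ is a smooth volume form on $Y\times\bD$, then
\begin{equation}\label{psi}
\int_We^{m(\psi-\ell)}d\lambda<\infty,\qquad \ell\le\psi+O(1),\qquad \psi=\log|\zeta_N|^2+O(1)\ \text{ on }\cY.
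\end{equation}
The first property is the definition of $\mathfrak a$. The second is Demailly's consequence of the Ohsawa--Takegoshi theorem \cite{De}. In particular $\ell$ has poles bounded by $-N$, and Proposition \ref{volbound} gives
\begin{equation}\label{lower}
e\le\cV(-N).
\end{equation}
We put
$$D=-N+s\cA .$$

\emph{Step 2: an integrability estimate.} Let $v$ be the ray of a test configuration, with poles bounded by $D$, and let $\gamma=2\beta/m$. We claim that for some $t_0$,
\begin{equation}\label{integr}
\int_{t_0}^\infty e^{-\gamma t}\int_Ye^{\beta(v_t-\ell_t)}\,d\mu\,dt<\infty .
\end{equation}
It suffices to show that $e^{\beta(v-\ell)}\Phi$ is $d\lambda$--integrable on each $W$, where $\Phi=|z|^{2\gamma-2}\prod_j|\zeta_j|^{-2b_j}$. Write
$$e^{\beta(v-\ell)}\Phi=e^{\beta(\psi-\ell)}\cdot e^{\beta(v-\psi)}\Phi .$$
The first factor lies in $L^{m/\beta}$ by \eqref{psi}. By H\"older's inequality, we need the second to lie in $L^p$, where $1/p=1-\beta/m$.

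We check this on $\cY$, where $e^{v-\psi}\le C|\zeta_\cA|^{-2s}$ and all the divisors involved have simple normal crossings. Along a component of $\cB$ the condition is $pb_j<1$. It holds because $b_j\le1-\delta_0<1/p$. For a component $F$ of $\cY_0$, put
$$\kappa=\ord_FK_{\cY/Y\times\bP^1},\quad r=\ord_F(B\times\bP^1),\quad o=\ord_F(z),\quad a=\ord_F\cA=1+\kappa-r-o .$$
The condition along $F$ is $1+\kappa>p\,(\beta sa+r+(1-\gamma)o)$. Dividing by $p$ and using \eqref{param}, it becomes
\begin{equation}\label{condition}
sa+\gamma o>\frac\beta m(1+\kappa).
\end{equation}
The pair $(Y\times\bP^1,B_\red\times\bP^1+Y\times\{0\})$ is lc, so $\ord_F(B_\red\times\bP^1)\le1+\kappa-o$. Hence $r\le(1-\delta_0)(1+\kappa-o)$, which means $a\ge\delta_0(1+\kappa-o)$. It follows that
$$\frac\beta m(1+\kappa)\le\frac\beta m\Big(\frac a{\delta_0}+o\Big)\le sa+\frac\gamma2\,o .$$
As $o\ge1$, this proves \eqref{condition} and the claim.

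\emph{Step 3: comparison of energies.} By \eqref{integr} there are arbitrarily large $t$ with $\log\int e^{\beta(v_t-\ell_t)}d\mu\le\gamma t$. For such $t$, inequality \eqref{concave} and Jensen's inequality give
\begin{align*}
\beta\big(\AM(v_t)-\AM(\ell_t)\big)&\le\int\beta(v_t-\ell_t)\,\MA(\ell_t)\\
&\le\Ent(\ell_t)+\log\int e^{\beta(v_t-\ell_t)}d\mu\le\Ent(\ell_t)+\gamma t .
\end{align*}
Divide by $\beta t$ and let $t\to\infty$. By Theorem \ref{slope}, the test configuration of $v$ satisfies $\AM^\NA-e\le\mathfrak h/\beta+2/m$. Apply this to the test configurations $P_k$ that Proposition \ref{approx} attaches to $D$, and let $k\to\infty$. We find
\begin{equation}\label{upper}
\cV(D)-e\le s\,\mathfrak h_s,\qquad\text{where }\ \mathfrak h_s=\frac{\mathfrak h}{1-s}+2s .
\end{equation}
Now use the concavity of $\cV$, together with \eqref{lower} and \eqref{upper}:
\begin{equation}\label{deriv}
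s\,\partial_\cA\cV(D)\le\cV(D)-\cV(D-s\cA)=\cV(D)-\cV(-N)\le s\,\mathfrak h_s .
\end{equation}

\emph{Step 4: conclusion.} By Proposition \ref{approx} and \eqref{deriv}, we can fix $k$ such that the $\bG$--equivariant test configuration $P_k$ satisfies
$$\AM^\NA\ge\cV(D)-s,\qquad H^\NA\le\mathfrak h_s+s .$$
Let $v$ be its ray. Since $-N\le D$, the subgeodesic ray $\max(\ell,v)$ has poles bounded by $D$. Proposition \ref{volbound} and \eqref{upper} then give
\begin{equation}\label{close}
\limsup_{t\to\infty}\frac{I_1(\ell_t,v_t)}t\le2\cV(D)-e-\AM^\NA\le s(\mathfrak h_s+1).
\end{equation}

We have $J(\ell_t)\le-\AM(\ell_t)$. So Proposition \ref{cont}, Theorem \ref{slope} and \eqref{close} show that, for every $\tau>0$,
$$\limsup_{t\to\infty}\Big|\frac{\cM(\ell_t)-\Ent(\ell_t)}t-R^\NA-\bar S\,\AM^\NA\Big|\le\varepsilon':=(1+|\bar S|)\big(\tau|e|+C_\tau s(\mathfrak h_s+1)\big),$$
where $\cM-\Ent$ stands for $\AM_\eta+\bar S\,\AM$. Hence $\mathfrak h+R^\NA+\bar S\,\AM^\NA\le\cM^\infty+\varepsilon'$, and therefore
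$$\cM^\NA\le\cM^\infty+\varepsilon'+(\mathfrak h_s+s-\mathfrak h).$$
Since $\mathfrak h_s\to\mathfrak h$ as $s\to0$, the theorem follows by choosing first $\tau$ and then $s$ small.
\end{proof}

The two theorems combine as follows.

\begin{proposition}\label{destab}
Under the assumptions of Theorem \ref{ray}, for every $\varepsilon>0$ there is a $\bG$--equivariant normal ample test configuration with
$$\cM^\NA\le\sigma+\varepsilon,\qquad|J_\bT^\NA-1|\le\varepsilon .$$
\end{proposition}

\begin{proof}
Let $\ell$ be the ray of Theorem \ref{ray}. It has $\cM^\infty\le\sigma$ and $J_\bT(\ell_t)/t\to1$. Apply Theorem \ref{algebraic} with some $\varepsilon_1\le\varepsilon$. By \eqref{slopeT} and Proposition \ref{cont}, we get $|J_\bT^\NA-1|\le\tau+C_\tau\varepsilon_1$ for every $\tau>0$. Take $\tau=\varepsilon/2$ and then $\varepsilon_1$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
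If $\cM-\sigma J$ is bounded below, Theorem \ref{slope} gives $\cM^\NA\ge\sigma J^\NA$ for all test configurations. So $\sigma_{\rm an}\le\sigma_{\rm K}$. If $\sigma>\sigma_{\rm an}$, apply Proposition \ref{destab} with $\bG$ trivial and let $\varepsilon\to0$. This gives $\sigma_{\rm K}\le\sigma$, and hence $\sigma_{\rm K}\le\sigma_{\rm an}$.
\end{proof}

The first half of this proof only evaluates $\cM$ on the smooth potentials \eqref{FS}. So the analytic threshold is unchanged if $\cE$ is replaced by the space of smooth K\"ahler potentials on $X$.

\begin{proof}[Proof of Theorem \ref{thm3}]
The implication (ii)$\Rightarrow$(i) follows from Theorem \ref{slope} and \eqref{slopeT}.

Assume (i). By \eqref{cocycle}, the function $\xi\mapsto\cM(e^\xi\cdot0)-\cM(0)$ is linear. By Theorem \ref{slope}, its value at a cocharacter $\xi$ is the invariant $\cM^\NA$ of the corresponding product test configuration. This configuration is $\bG$--equivariant, since $\bT$ is central. So the linear function is non-negative at both $\xi$ and $-\xi$, and must vanish. Thus $\cM$ is $\bT$--invariant on $\bK$--invariant potentials.

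If (ii) failed for some $\sigma<\delta$, Proposition \ref{destab} and (i) would give $\delta(1-\varepsilon)\le\sigma+\varepsilon$ for all $\varepsilon>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
By Theorem \ref{thm1}, $\cM$ is coercive. Take a minimizing sequence with $\sup u_j=0$. Then $\AM(u_j)$ is bounded, so $\Ent(u_j)$ is bounded by \eqref{linbound}. Theorem \ref{compact} and the lower semicontinuity of $\cM$ yield a minimizer.

For families as in the statement, with klt central fibre, two results are proved in \cite{PTT}. First, the analytic threshold $\sigma_{\rm an}$ of the fibres is lower semicontinuous at the origin. Second, if the other fibres are smooth and the K--energy of the central fibre is coercive, then the central fibre carries a singular cscK metric. The second result gives the last assertion. By the first, the nearby fibres, which are klt, have coercive K--energy. They are therefore uniformly K--stable by Theorem \ref{thm1}.
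\end{proof}

\end{document}
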